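\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}[lemma]{Definition}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{example}{Example}
\newtheorem{question}{Question}
\numberwithin{equation}{section}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\sn}{sn}
\DeclareMathOperator{\ct}{ct}
\DeclareMathOperator{\dist}{dist}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathcal{T}}

\begin{document}
\title{\bf On ball packings with nonnegative curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In this paper, we show that the combinatorial scalar curvature of Cooper and Rivin obeys the topological restrictions of Riemannian scalar curvature. If a closed triangulated 3-manifold carries a ball packing of nonnegative curvature, then either the packing is flat or the manifold has a smooth metric of positive scalar curvature. Nothing is assumed about the triangulation or the radii: cone angles may be large, and the balls may cross faces and overlap. We deduce a combinatorial Geroch theorem, a positive mass theorem, and a characterization of positive scalar curvature by ball packings on finite covers. The proof rests on a new existence theorem, valid in every dimension $n\ge3$: a closed manifold admits positive scalar curvature as soon as some tensor $g-\nabla^2W$ is positive definite and pairs negatively with the Einstein tensor of $g$. We build $W$ from the Apollonian gaskets in the faces of the packing.
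\end{abstract}
\tableofcontents

\section{Introduction}
\subsection{Background and Preliminaries}
Cooper and Rivin \cite{CR} proposed ball packings as a three-dimensional counterpart of Thurston's circle packings. Let $M$ be a closed connected 3-manifold with a simplicial triangulation $\T$, whose vertices are $v_1,\dots,v_N$. A \emph{ball packing} is a vector $r\in\R^N_{>0}$ such that the lengths $l_{ij}=r_i+r_j$ make every tetrahedron a nondegenerate Euclidean tetrahedron. These are the real packings of \cite{GJS}, and we write $\mathcal M_\T$ for the set of them.

Gluing the tetrahedra gives a piecewise flat metric. Let $\theta_{ij}$ be its cone angle along the edge $\{ij\}$, and put $\kappa_{ij}=2\pi-\theta_{ij}$. The unit directions at $v_i$ form the \emph{link} $\Sigma_i$, a 2-sphere of curvature $1$ with cone angles $\theta_{ij}$. The \emph{combinatorial scalar curvature} is the solid angle defect
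\begin{equation}\label{K}
K_i=4\pi-\operatorname{Area}(\Sigma_i)=\sum_{j\sim i}\kappa_{ij},
\end{equation}
where the second equality is the Gauss--Bonnet formula. The packing is \emph{flat} if all $\kappa_{ij}$ vanish. In that case the metric is a smooth flat metric on $M$.

Cooper and Rivin proved that $K$ determines $r$ locally up to scaling, and Xu \cite{Xu} proved it globally; see \cite{HHL} for other background geometries. Glickenstein \cite{G1,G2} introduced the combinatorial Yamabe flow in order to find packings of constant curvature. Ge, Jiang and Shen \cite{GJS} extended this flow through degenerations and defined the combinatorial Yamabe invariant
\[
Y_\T=\inf_{r\in\mathcal M_\T}\frac{\sum_iK_ir_i}{\sum_ir_i}.
\]
They showed that a packing of constant curvature, if there is one, has $K_i\equiv Y_\T$. They named as their final goal a description of $K(\mathcal M_\T)$ by the combinatorics of $\T$ and the topology of $M$.

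In the smooth theory, the link between scalar curvature and topology is given by the theorems of Schoen--Yau \cite{SY} and Gromov--Lawson \cite{GL}: a closed 3-manifold with an aspherical connected summand has no metric of positive scalar curvature. It is natural to ask whether $K$ has the same property.\\[8pt]
\noindent\textbf{Obstruction Problem:} \emph{Does a ball packing with $K\ge0$ restrict the topology of $M$ as a metric of nonnegative scalar curvature does?}\\[8pt]
Li and Mantoulidis \cite{LM} proved that edge singularities with cone angles at most $2\pi$ do not create positive scalar curvature, and that larger angles can. The condition $K_i\ge0$ only controls a sum of the $\kappa_{ij}$, so edges with $\theta_{ij}>2\pi$ are typical here. Moreover, a ball may cross the opposite face of a tetrahedron and overlap other balls, and the linearization of $K$ need not satisfy a maximum principle \cite{G1,G2}.

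\subsection{Main results}
Our main theorem solves the Obstruction Problem for all ball packings.

\begin{theorem}\label{main}
Suppose that $(M,\T)$ has a ball packing with $K_i\ge0$ for all $i$. Then either the packing is flat, or $M$ admits a smooth metric of positive scalar curvature.
\end{theorem}

\begin{corollary}\label{geroch}
Suppose that $M$ has no metric of positive scalar curvature. Then for every triangulation,
\[
K(\mathcal M_\T)\cap\R^N_{\ge0}\subset\{0\}.
\]
If there is a packing of constant curvature, then $Y_\T\le0$, with equality exactly when this packing is flat.
\end{corollary}

Thus a ball packing on the 3-torus with $K\ge0$ is flat, and every ball packing on a closed hyperbolic manifold has a vertex of negative curvature. There is a converse up to finite covers.

\begin{theorem}\label{cover}
A closed connected orientable 3-manifold admits positive scalar curvature if and only if some finite cover has a triangulation with a ball packing satisfying $K_i>0$ for all $i$.
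\end{theorem}

For the positive mass theorem we use the rock salt packing $(\T^0,r^0)$ of $\R^3$. It has unit balls at the points of the face-centered cubic lattice, and balls of radius $\sqrt2-1$ in the octahedral holes. Let $x_i$ denote the centers.

\begin{theorem}\label{pmt}
Let $\T$ be a connected triangulated 3-manifold without boundary that coincides with $\T^0$ outside finite subcomplexes. Let $r$ be a ball packing on $\T$ with $K\ge0$ and
\[
r_i/r_i^0=1+m/|x_i|+o(1/|x_i|)\qquad\text{as }|x_i|\to\infty.
\]
Then $m\ge0$. If $r=r^0$ outside a finite set, then $r$ is flat.
\end{theorem}

The rigidity in Theorem \ref{main} comes from a statement about general piecewise flat metrics. Given edge lengths $l$ and vertex weights $q\in\R^N$, Glickenstein's scalar curvature \cite{G3} is
\begin{equation}\label{S}
S_i=\sum_{j\sim i}d_{ij}\kappa_{ij},\qquad d_{ij}=\frac{l_{ij}^2+q_i-q_j}{2l_{ij}}.
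\end{equation}
For a ball packing we take $q_i=r_i^2$. Then $d_{ij}=r_i$ and $S_i=r_iK_i$.

\begin{theorem}\label{local}
Every ball packing has a neighborhood in the space of pairs $(l,q)$ with the following property. If some pair in it has $S_i>0$ for all $i$, then $M$ admits positive scalar curvature.
\end{theorem}

Ball packings are special in this respect. Example \ref{spike} shows that \emph{every} closed 3-manifold has a Delaunay piecewise flat metric with $S_i>0$ for all $i$.

The analytic tool is the following theorem, which may be of independent interest. For a Riemannian metric $g$ with Einstein tensor $G=\mathrm{Ric}-\frac12Rg$, and a function $W$, put
\begin{equation}\label{Amu}
A=g-\nabla^2W,\qquad \mu=-2\langle G,A\rangle .
\end{equation}

\begin{theorem}\label{smooth}
Let $(M^n,g)$ be a closed Riemannian manifold with $n\ge3$. If there is a smooth function $W$ with $A>0$ and $\mu>0$, then $M$ admits a metric of positive scalar curvature.
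\end{theorem}

For $W=0$ we have $\mu=(n-2)R$. In dimension three, $-G(e,e)$ is the sectional curvature of $e^\perp$ for each unit vector $e$. So $\mu$ does not see the curvature concentrated along an edge if $A$ vanishes in the direction of that edge. We find a function $W$ with this property on every ball packing. The curvature is then carried to the vertices, where only the sum \eqref{K} matters.

Several ideas have precedents. The threshold $4\pi$ for the area of a link is the one in Herzlich's positive mass theorem with a spherical inner boundary \cite{He}. The use of barriers follows Kazdan and Warner \cite{KW}. The metrics in Section \ref{sec2} can be seen as cross-sections of a null cone, as in \cite{RS}. The slowly varying collars in Section \ref{vertices} are modeled on those of Mantoulidis and Schoen \cite{MS}, and Theorem \ref{pmt} uses Lohkamp's reduction to the torus \cite{Lo}.

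We do not determine the whole set $K(\mathcal M_\T)$. We also do not treat the virtual packings of \cite{GJS}, in which tetrahedra may degenerate.

\begin{question}
Does Theorem \ref{main} hold for virtual packings and their extended curvature?
\end{question}

Section \ref{sec2} proves Theorem \ref{smooth}. Section \ref{sec3} constructs a Lipschitz potential on any ball packing, and Section \ref{sec4} regularizes it. Section \ref{sec5} removes the singularities of the metric and proves Theorem \ref{local}. Section \ref{sec6} deduces the other results. An elementary lemma is proved in the Appendix.

\section{A criterion for positive scalar curvature}\label{sec2}
\subsection{A nonlinear conformal class}
Assume the hypotheses of Theorem \ref{smooth}, with $M$ connected. Let $\varphi_\tau$ be the flow of $-\nabla W$, and put
\[
g_\tau=e^{2\tau}\varphi_\tau^*g,\qquad A_\tau=e^{2\tau}\varphi_\tau^*A=\tfrac12\partial_\tau g_\tau>0 .
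\]
For a function $u$ on $M$, define a metric by $g[u](x)=g_{u(x)}(x)$. When $W=0$ this is $e^{2u}g$. The second order terms of the scalar curvature of a metric $\tilde g$ are $\tilde g^{ik}\tilde g^{jl}(\partial_i\partial_j\tilde g_{kl}-\partial_i\partial_k\tilde g_{jl})$. Hence
\begin{equation}\label{Ru}
R(g[u])=-a^{ij}(x,u)\nabla_i\nabla_ju+b(x,u,du).
\end{equation}
Here $a(\cdot,\tau)=2\big((\tr A_\tau)g_\tau-A_\tau\big)$, with traces and indices taken in $g_\tau$. It is positive definite. The function $b$ is smooth, is a polynomial of degree at most two in $du$, and satisfies $b(\cdot,\tau,0)=R(g_\tau)$.

Write $\mathcal E(\tilde g)=\int_MR(\tilde g)\,dv_{\tilde g}$, and let $|\cdot|$ denote $g$-volume.

\begin{lemma}\label{energy}
For every smooth $u$,
\[
\mathcal E(g[u])\ge(\min\mu)\int_{-\infty}^{\infty}e^{(n-2)\tau}\,\big|\varphi_\tau(\{u>\tau\})\big|\,d\tau .
\]
\end{lemma}
\begin{proof}
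Let $\Gamma$ be the difference of the Levi-Civita connections of $\tilde g$ and $g$. The standard integration by parts gives
\[
\mathcal E(\tilde g)=\int_M\tilde g^{ij}\big(\mathrm{Ric}(g)_{ij}+\Gamma^k_{il}\Gamma^l_{jk}-\Gamma^k_{ij}\Gamma^l_{kl}\big)\,dv_{\tilde g}.
\]
Take $\tilde g=g[u]$ and $p=du$. Then $\Gamma$ is affine in $p$, with linear part $\tilde g^{kl}(p_iA_{jl}+p_jA_{il}-p_lA_{ij})$, where $A$ stands for $A_{u(x)}$. So the integrand is a polynomial of degree two in $p$. Its quadratic part, computed in $\tilde g$, is
\[
|p|^2\big((\tr A)^2-|A|^2\big)-2(\tr A)A(p,p)+2|Ap|^2=2|p|^2\sigma_2(A|_{p^\perp})\ge0 .
\]
A term $X^i(x,u)\,\partial_iu$ equals $\dv(\widehat X(x,u))-(\dv_x\widehat X)(x,u)$, where $\partial_\tau\widehat X=X$. Therefore
\[
\mathcal E(g[u])=\int_M\Psi(x,u)\,dv_g+Q(u),
\]
where $\Psi$ is smooth and $Q\ge0$ is the integral of a quadratic form in $du$.

Take the first variation at a constant $u=\tau$. The term $Q$ does not contribute, and the variation of $\mathcal E$ is $-\int\langle G,\delta g\rangle$. Thus
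\[
\partial_\tau\Psi\,dv_g=-2\langle G(g_\tau),A_\tau\rangle_{g_\tau}\,dv_{g_\tau}=e^{(n-2)\tau}\varphi_\tau^*(\mu\,dv_g).
\]
Also $\int\Psi(x,\tau)\,dv_g=\mathcal E(g_\tau)=e^{(n-2)\tau}\mathcal E(g)$, which tends to $0$ as $\tau\to-\infty$. Integrating $\partial_\tau\Psi$ from $-\infty$ to $u(x)$ proves the lemma.
\end{proof}

\subsection{The proof of Theorem \ref{smooth}}
Put $\Lambda=\max\tr_gA$. The mean of $\tr_gA$ is $n$, so $\Lambda\ge n$. Moreover $dv_{g_\tau}\le e^{\Lambda\tau}dv_g$ for $\tau\ge0$. Fix $C_0>\max(0,\max R(g))$. For $H>0$ choose a smooth function $\beta$ such that
\[
\beta(\tau)\le C_0e^{-\Lambda\tau}\ \text{ with equality for }\tau\le H,\qquad \beta(H+1)<\min R(g_{H+1}).
\]

\begin{lemma}\label{exist}
There is a smooth $u$ with $0<u<H+1$ and $R(g[u])=\beta(u)$.
\end{lemma}
\begin{proof}
For $\lambda\in[0,1]$ consider the equation
\begin{equation}\label{homotopy}
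\lambda\big(R(g[u])-\beta(u)\big)+(1-\lambda)\big(-\Delta u+u-\tfrac12\big)=0,
\end{equation}
and write it as $-a_\lambda^{ij}(x,u)\nabla_i\nabla_ju+b_\lambda(x,u,du)=0$. Suppose $0\le u\le H+1$. By \eqref{Ru}, the left side is negative at a point where $u=0$, and positive at a point where $u=H+1$. So a solution takes neither value.

In this range of $u$ the equation has the form $\dv(a_\lambda(x,u)\nabla u)=f(x,u,du)$, where $a_\lambda$ is smooth and uniformly elliptic and $|f|\le C(1+|du|^2)$. Bounded solutions of such equations satisfy an a priori $C^{1,\alpha}$ estimate \cite[Chapter 4]{LU}.

Let $\Phi_\lambda(v)$ be the solution $u$ of $-a^{ij}_\lambda(x,v)\nabla_i\nabla_ju+u=v-b_\lambda(x,v,dv)$. This defines a compact homotopy on $C^{1,\alpha}(M)$, and $\Phi_0\equiv\frac12$. For large $C$ it has no fixed point on the boundary of $\{0<v<H+1,\ \|v\|_{C^{1,\alpha}}<C\}$. By the Leray--Schauder degree, $\Phi_1$ has a fixed point in this set. It is smooth by Schauder theory.
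\end{proof}

\begin{proof}[Proof of Theorem \ref{smooth}]
We claim that $m=\max u\le H$ when $H$ is large. This gives $R(g[u])=C_0e^{-\Lambda u}>0$. All constants below are independent of $H$. By the choice of $\beta$,
\begin{equation}\label{upper}
\mathcal E(g[u])\le C_0|M|.
\end{equation}

Suppose $m>H$, and put $v=(u-m)\circ\varphi_m^{-1}$. Then $\max v=0$ and $g[u]=e^{2m}\varphi_m^*g[v]$. On $O=\{v>-1\}$ we have
\[
R(g[v])=e^{2m}\beta(v+m)\le C_0e^{\Lambda}.
\]
On $O$ the coefficients in \eqref{Ru} involve only $\tau\in[-1,0]$. So $\dv(a\nabla v)\ge-C(1+|dv|^2)$ there, with $a=a(x,\max(v,-1))$ uniformly elliptic. For a fixed large $N_0$, the function $V=(e^{N_0v}-e^{-N_0})_+$ therefore satisfies $\dv(a\nabla V)\ge-C\mathbf 1_O$ weakly on $M$. The local boundedness of subsolutions \cite[Theorem 8.17]{GT} gives
\[
1-e^{-N_0}=\max V\le C\big(\|V\|_{L^2}+\|\mathbf 1_O\|_{L^n}\big)\le C|O|^{1/n}.
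\]
Hence $|O|\ge c>0$.

For $\tau\in[m-2,m-1]$ the set $\varphi_\tau(\{u>\tau\})$ contains $\varphi_{\tau-m}(O)$, which has volume at least $c'>0$. Lemma \ref{energy} now gives $\mathcal E(g[u])\ge c''e^{(n-2)H}$. This contradicts \eqref{upper} for large $H$.
\end{proof}

\section{The Apollonian potential}\label{sec3}
From now on $M$ has dimension three, and a ball packing $r$ is fixed. The \emph{skeleton} is the union of the closed edges. The point of $\{ij\}$ at distance $r_i$ from $v_i$ is denoted by $p_{ij}$.

\subsection{Gaskets in the faces of a tetrahedron}
Let $f$ be a face. The open discs $D_i$ of radius $r_i$ about its three vertices are mutually tangent, and they enclose a curvilinear triangle in $f$. Fill this triangle with successive inscribed discs. Let $\mathcal A_f$ be the family of all these open discs, including the three vertex discs. The \emph{gasket} of $f$ is the compact set
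\[
Z_f=f\setminus\bigcup_{D\in\mathcal A_f}D.
\]
Let $T\subset\R^3$ be a tetrahedron of the packing. For a disc $D$ belonging to a face of $T$, let $\widehat D$ be the open ball with the same center and radius.

\begin{lemma}\label{gasket}
Let $f=\{123\}$ and $f'=\{124\}$ be faces of $T$, and let $D\in\mathcal A_{f'}\setminus\{D_1,D_2\}$. Then the closure of $\widehat D$ is disjoint from $Z_f$.
\end{lemma}
\begin{proof}
The point $p_{12}$ is not in the closure of $\widehat D$. Invert at $p_{12}$ and rescale, so that $\widehat D_1$ and $\widehat D_2$ become the half-spaces $\pm z>\frac12$. The line $v_1v_2$ becomes the $z$-axis, and each half-plane bounded by it is preserved. The balls $\widehat D_3$ and $\widehat D_4$ become tangent balls of diameter $1$. Their centers lie in $z=0$, at distances $a,b>0$ from the axis. If $\phi$ is the dihedral angle, then
\begin{equation}\label{tangent}
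(a-b)^2+2ab(1-\cos\phi)=1,\qquad\text{so }|a-b|<1 .
\end{equation}

Let $\rho$ be the distance from the axis. Use the coordinates $(x,z)=(\rho-a,z)$ in the half-plane of $f$, and $(x,z)=(\rho-b,z)$ in that of $f'$. In both half-planes the discs become part of one Apollonian packing of the strip $|z|\le\frac12$. This packing is invariant under $x\mapsto x+1$. The disc $D$ becomes one of its discs, with center $(x_0,z_0)$, $x_0\ge0$, and radius $\varrho\le\frac12$. A point of $Z_f\setminus\{p_{12}\}$ becomes a point $(x,z)$ with $x\ge0$ that lies in none of its open discs.

Put $y=x-x_0$. By \eqref{tangent}, the squared distance in space from this point to the center of the image of $\widehat D$ is
\begin{align*}
&(a-b+y)^2+2(a+x)(b+x_0)(1-\cos\phi)+(z-z_0)^2\\
&\qquad\ge y^2+2(a-b)y+1+(z-z_0)^2 .
\end{align*}
If $y=0$, this is at least $1>\varrho^2$. If $y\ne0$, it exceeds $(|y|-1)^2+(z-z_0)^2$. The last expression is the squared planar distance from $(x_0,z_0)$ to one of the points $(x\pm1,z)$. By periodicity it is at least $\varrho^2$.
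\end{proof}

\subsection{A semiconcave function on the packing}
Let $Z_T$ be $T$ minus the open balls $\widehat D$ of all four faces, and define
\[
w(x)=\tfrac12\dist(x,Z_T)^2,\qquad x\in T.
\]
Near $v_i$ we use polar coordinates $(s,\omega)$, where $s$ is the distance from $v_i$ and $\omega\in\Sigma_i$.

\begin{proposition}\label{w}
The function $w$ is well defined and continuous on $M$. Moreover:
\begin{enumerate}
\item[(1)] In flat charts off the skeleton, $w-\frac12|x|^2$ is locally concave.
\item[(2)] On each edge at $v_i$ we have $w=\frac12(r_i-s)^2$.
\item[(3)] The 1-skeleton of $\Sigma_i$ has a closed neighborhood $\Omega_i$ such that, on each tetrahedron $T$ at $v_i$,
\[
w\le\tfrac12r_i^2+\tfrac12s^2-s\,h^0(\omega),\qquad h^0(\omega)=r_i\max\{\langle\omega,\omega'\rangle:\omega'\in\Omega_i\text{ points into }T\}.
\]
In particular $w\le\frac12(r_i-s)^2$ when $\omega\in\Omega_i$.
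\end{enumerate}
\end{proposition}
\begin{proof}
By Lemma \ref{gasket}, $Z_f\subset Z_T$ for each face $f$ of $T$. Let $x\in f$. If $x\in Z_f$, then $w(x)=0$. Otherwise $x$ lies in some $D\in\mathcal A_f$. Since $\widehat D$ misses $Z_T$, a nearest point of $Z_T$ is then a nearest point of $\partial D\cap f\subset Z_f$. So $w|_f$ depends only on $f$, and (2) holds.

At any point $x_0$ off the skeleton choose a nearest point $y$, taking $y\in Z_f$ if $x_0\in f$. Then $w\le\frac12|x-y|^2$ near $x_0$, on both sides of $f$, with equality at $x_0$. Thus $w-\frac12|x|^2$ has a local affine upper support at every point. This proves (1).

For (3) it suffices to show that $v_i+r_i\omega\in Z_T$ whenever $\omega$ points into $T$ and is close to the boundary of its spherical triangle. The open balls of the three faces at $v_i$ miss the sphere $\partial\widehat D_i$. The opposite face and the closures of its inscribed balls form a compact set. By Lemma \ref{gasket}, this set misses the three arcs $\partial D_i\cap f$, where $f\ni v_i$. So it misses a neighborhood of these arcs.
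\end{proof}

For a function $h$ on a surface with metric $\gamma$, write
\[
B(\gamma,h)=\nabla^2h+h\gamma .
\]
The next lemma is proved in the Appendix.

\begin{lemma}\label{h1}
There is a function $h^1$ on $\Sigma_i$, smooth off the cone points, with $0<h^1\le h^0$ and $B>0$. It equals $r_i$ on a connected open neighborhood $O_i$ of the 1-skeleton of $\Sigma_i$.
\end{lemma}

\section{Smooth potentials on nearby metrics}\label{sec4}
\subsection{The model at a vertex}
To gain strict inequalities we let the tetrahedra be slightly spherical. Let $P=(l,q,k)$, with $k\ge0$, be close to the value $P_0=((r_i+r_j),(r_i^2),0)$ given by the packing. Let $g_P$ be the metric in which each tetrahedron has constant curvature $k$ and edge lengths $l$. Define $S_i(P)$ by \eqref{S}, using the cone angles of $g_P$. Put $\sn s=\sin(\sqrt k\,s)/\sqrt k$, with $\sn s=s$ if $k=0$, and $\ct=\sn'/\sn$.

Near $v_i$ we have $g_P=ds^2+\sn^2(s)\,\gamma_P$. Let $\vartheta$ be the distance in the link from the cone point of the edge $\{ij\}$. Fix a small $\vartheta_0$, so that the discs $\Delta_j=\{\vartheta\le\vartheta_0\}$ are disjoint and lie in $O_i$. We identify the links for all $P$ by maps which, on each $\Delta_j$, preserve $\vartheta$ and rescale the angle. We do this so that $\gamma_P$ depends smoothly on $P$ off the cone points.

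Fix a function $\chi$ on the link that is smooth and positive off the cone points and equals $1-\cos\vartheta$ on each $\Delta_j$. Fix smooth functions $\zeta_j$ equal to $1$ on $\Delta_j$ and to $0$ on the other discs. For small $\eta>0$ put
\begin{equation}\label{h}
h=h^1+\sum_j(d_{ij}-r_i)\zeta_j-\eta\chi .
\end{equation}
For $\eta$ and $P-P_0$ small we have $h>0$, $B(\gamma_P,h)\ge c\gamma_P$, and $|dh|^2+|d\chi|^2\le C\chi$. The model at $v_i$ is
\begin{equation}\label{model}
W_0=\tfrac12q_i+\tfrac12s^2-s\,h-s^3\chi .
\end{equation}
Let $A^\perp$ be the restriction of $A$ to the level sets of $s$, and let $e$ be a unit vector tangent to them. The Hessian formula for a warped product gives, in orthonormal frames,
\begin{equation}\label{Avertex}
\begin{gathered}
A(\partial_s,\partial_s)=6s\chi,\qquad |A(\partial_s,e)|\le Cs(|dh|+|d\chi|),\\
A^\perp=s^{-1}\big(B+O(s^2)\big).
\end{gathered}
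\end{equation}
The Schur complement of $A^\perp$ is thus at least $6s\chi-Cs^3\chi$. So $A>0$ off the edges for small $s$, uniformly in $P$.

\subsection{The global potential}
Near an edge $\{ij\}$ we use cylindrical coordinates $(z,\rho,\alpha)$. Here $z$ is arclength on the edge from $v_i$, $\rho$ is the distance from the edge, and $\alpha\in\R/\theta_{ij}\mathbb Z$.

\begin{proposition}\label{W}
For each small $\eta>0$ there is $s_0>0$ such that, for all $P$ close enough to $P_0$, there is a function $W$ on $(M,g_P)$ with the following properties.
\begin{enumerate}
\item[(1)] Off the skeleton, $W$ is smooth and $A>0$.
\item[(2)] On each ball $\{s\le s_0\}$, $W$ is given by \eqref{model} up to a constant.
\item[(3)] Near each open edge, $W$ is a smooth function of $(z,\rho^2)$. On the edge, $W_{zz}=1$ and $A$ is positive definite on the normal plane.
\end{enumerate}
\end{proposition}
\begin{proof}
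\emph{Step 1. The edges at $P=P_0$.} Near the edge $\{ij\}$ we have $s\chi=s-z$. So \eqref{model} equals
\begin{equation}\label{edge}
\tfrac12(z-r_i)^2+\tfrac12\rho^2-\frac{\rho^2}{2a(z)}+O(\rho^4),
\end{equation}
with $a(z)=z/(r_i-\eta+z^2)$. For small $z>0$ we have $a''<0$, $a>z/r_i$ and $a'>1/r_i$. The same holds at the other end, with $l_{ij}-z$ and $r_j$. Hence, at points close enough to the ends, the tangent lines of $a$ pass above $(r_i,1)$. We can therefore join the two germs by a smooth function on $(0,l_{ij})$ with
\begin{equation}\label{tent}
a''<0,\qquad a(z)>\min\big(z/r_i,\ (l_{ij}-z)/r_j\big).
\end{equation}
Cut off the term $O(\rho^4)$ away from the ends. Then \eqref{edge} extends $W_0$ to a neighborhood of the skeleton.

In the frame $(\rho^{-1}e_z,e_\rho,e_\alpha)$, where the $e$'s are unit vectors, $A$ extends continuously to $\rho=0$ with value
\begin{equation}\label{matrix}
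\begin{pmatrix}a'^2/a^3-a''/(2a^2)&-a'/a^2\\-a'/a^2&1/a\end{pmatrix}\oplus\Big(\frac1a\Big).
\end{equation}
The $2\times2$ block has determinant $-a''/(2a^3)>0$. So $A>0$ off the skeleton, in a neighborhood of it.

\emph{Step 2. Gluing with $w$.} On the skeleton $W_0=w$. Near a vertex, Proposition \ref{w}(3) gives $W_0-w\ge s\chi(\eta-s^2)$. Near an open edge, applied at both ends, it gives
\[
w\le\tfrac12(z-r_i)^2+\tfrac12\rho^2-\tfrac12\rho^2\max\Big(\frac{r_i}{z},\frac{r_j}{l_{ij}-z}\Big)+O(\rho^4).
\]
By \eqref{tent}, the skeleton has a compact neighborhood $\mathcal N$ in which, off the skeleton, $W_0>w$ and $A>0$. Choose $c>0$ with $W_0-w>2c$ on $\partial\mathcal N$.

Multiply $w$ by a constant slightly less than $1$, and mollify it with a radial kernel in flat charts. By Proposition \ref{w}(1), outside any given neighborhood of the skeleton we obtain a smooth $w'$, as close to $w$ as we wish, with $\nabla^2w'<g$. On $\mathcal N$ let $W$ be a regularized minimum of $W_0-c$ and $w'$ (see the Appendix). It equals $W_0-c$ near the skeleton and $w'$ near $\partial\mathcal N$. Extend it by $w'$. This proves the proposition for $P_0$.

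\emph{Step 3. Nearby $P$.} Define $W_0$ by \eqref{model} near the vertices. Along the edges use
\[
\tfrac12q_i+\tfrac12z^2-d_{ij}z+\tfrac12(1-1/a)\rho^2 ,
\]
with the variable of $a$ rescaled to the new length, and join the formulas by the cutoffs of Step 1. By \eqref{S}, all the formulas agree on the edge itself, so $W_{zz}=1$ there. Thus $A(e_z,e_z)$ is even in $\rho$ and vanishes at $\rho=0$, while $A(e_z,e_\rho)$ is odd. The matrix of $A$ in the frame of \eqref{matrix} is therefore continuous in $(z,\rho,P)$ up to $\rho=0$. Together with \eqref{Avertex}, this gives $A>0$ off the skeleton, in a neighborhood of it whose size does not depend on $P$.

Outside a smaller neighborhood, the constant curvature charts and their transition maps depend smoothly on $P$. After an identification by diffeomorphisms, $g_P$ converges smoothly there as $P\to P_0$, and so does $W_0$ where it is defined. We join $W_0-c$ to the function of Step 2 by a fixed cutoff. The inequality $A>0$ is strict on this compact region, so it persists.
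\end{proof}

\section{Removing the singularities}\label{sec5}
Now let $k>0$, and let $W$ be as in Proposition \ref{W}. Off the skeleton $-G=kg$, so $\mu=2k\tr A>0$. We smooth the metric while keeping $A\ge0$ and $\mu>0$. For a symmetric $2\times2$ matrix $H$ we write $\cof H=(\tr H)I-H$. The Gauss curvature of a surface metric $\gamma$ is $K_\gamma$.

\subsection{The edges}
Near an edge of cone angle $\theta$, the metric is $g_2+\sn^2(\rho)\,d\alpha^2$, where $g_2$ is a metric of curvature $k$ in the variables $(z,\rho)$. Choose a positive smooth function $b(z,\rho^2)$ that equals $\sn s$ in the balls $\{s\le s_0\}$ at both ends. Put $\sigma=\sn(\rho)/b$. In these balls $\sigma=\sin\vartheta$.

For small $\varepsilon>0$ choose a smooth monotone function $L$ with $|L'|+|L''|\le\varepsilon$, such that $L=0$ on $[\log\varepsilon,\infty)$ and $L=\log(2\pi/\theta)$ near $-\infty$. Replace the metric near the edge by
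\[
g_2+m^2d\alpha^2,\qquad m=e^{L(\log\sigma)}\sn\rho .
\]
The new metric and $W$ are smooth across the open edge. In the ball $\{s\le s_0\}$ the metric is $ds^2+\sn^2(s)\,\hat\gamma$, where $\hat\gamma$ is a smooth metric on the link.

\begin{lemma}\label{edges}
For small $\varepsilon$, the new metric satisfies $A\ge0$ and $\mu>0$ off the vertices. On each link, $B(\hat\gamma,h)\ge c\hat\gamma$ with $c$ independent of $\varepsilon$, and
\begin{equation}\label{reservoir}
k\tr B+6\chi(K_{\hat\gamma}-1)>0 .
\end{equation}
\end{lemma}
\begin{proof}
First consider $s\ge s_0$. Let $H=-\nabla^2m/m$, computed in $g_2$, and let $A'$ be the restriction of $A$ to the $(z,\rho)$-plane. Then
\[
\tfrac12\mu=\langle\cof H,A'\rangle+kA(e_\alpha,e_\alpha),\qquad A(e_\alpha,e_\alpha)=1-\langle dW,d\log m\rangle,
\]
and $A'$ does not depend on $m$. The function $\log\sigma-\log\rho$ is smooth and even in $\rho$. So the $(zz,z\rho,\rho\rho)$ components satisfy
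\begin{align*}
H-kg_2&=\big(O(\varepsilon),\,O(\varepsilon/\rho),\,O(\varepsilon/\rho^2)\big),\\
A'&=\big(O(\rho^2),\,O(\rho),\,O(1)\big),
\end{align*}
where the second line uses Proposition \ref{W}(3). Also $W_\rho=O(\rho)$. Hence $\mu$ and $A(e_\alpha,e_\alpha)$ change by $O(\varepsilon)$. Both had positive lower bounds.

In $\Delta_j$ we have $\hat\gamma=d\vartheta^2+e^{2L}\sin^2\vartheta\,d\alpha^2$. Thus
\begin{equation}\label{Khat}
|K_{\hat\gamma}-1|\le C\varepsilon/\vartheta^2 ,
\end{equation}
and the Hessians of $h$ and $\chi$ change by $O(\varepsilon)$. This gives the bound on $B$ and \eqref{reservoir}. Formula \eqref{Avertex} still holds, so $A\ge0$ for $s\le s_0$. There $-G=kg+(K_{\hat\gamma}-1)\sn^{-2}(s)\,ds^2$, and therefore
\[
\tfrac12\mu=k\tr A+6s\chi(K_{\hat\gamma}-1)/\sn^2s\ge(ck-C\varepsilon)/s>0 .\qedhere
\]
\end{proof}

We record a consequence of \eqref{Khat} and the Gauss--Bonnet formula. Let $f=f(0)+O(\vartheta^2)$ on $\Delta_j$, and let $\vartheta_1\le\vartheta_0$. The integral of $f(K_{\hat\gamma}-1)$ over $\{\vartheta\le\vartheta_1\}$ is bounded uniformly in $\varepsilon$ and $\vartheta_1$. Moreover
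\begin{equation}\label{flux}
\int_{\vartheta\le\vartheta_1}f\,(K_{\hat\gamma}-1)\,dv_{\hat\gamma}=f(0)\kappa_{ij}+O(\varepsilon)\qquad\text{if }\sin\vartheta_1\ge\varepsilon .
\end{equation}

\subsection{A deformation of the links}
\begin{definition}
A smooth metric $\gamma$ and a smooth function $h>0$ on $S^2$ form a \emph{good pair} if $B=B(\gamma,h)>0$ and there is a vector field $Y$ with
\begin{equation}\label{good}
h+Y(h)>0,\qquad \dv\big((\cof B)Y\big)<h(K_\gamma-1).
\end{equation}
\end{definition}

A good pair has $\Phi(\gamma,h):=\int h(K_\gamma-1)\,dv_\gamma>0$. If $h$ is constant this condition is also sufficient, as one sees by solving a Poisson equation. The next lemma is the only place where the sign of the combinatorial curvature is used.

\begin{lemma}\label{path}
Fix $\eta$ small enough. If $P$ is close enough to $P_0$, if $S_i(P)>0$, and if $\varepsilon$ is small, then a smooth path of good pairs joins $(\hat\gamma,h)$ to $(\gamma_*,r_i)$, where $\gamma_*$ is round with curvature greater than $1$.
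\end{lemma}
\begin{proof}
Put $h_\lambda=(1-\lambda)h+\lambda r_i$ for $\lambda\in[0,1]$, and let $c\le1$.

\emph{Step 1. If $\eta$, $1-c$, $P-P_0$ and $\varepsilon$ are below a fixed threshold, then $(c\hat\gamma,h_\lambda)$ is good whenever $\Phi(c\hat\gamma,h_\lambda)>0$.}

We write $o(1)$ for quantities that tend uniformly to zero with these four parameters. The tensor $B$ is uniformly positive. Let $F=h_\lambda(K_{\hat\gamma}-c)\,dv_{\hat\gamma}$, so that $\int F=\Phi$. It suffices to find a smooth 1-form $\beta$ with
\[
F-d\beta>0,\qquad |\beta|\,|dh_\lambda|=o(1).
\]
Indeed, we can then define $Y$ by $\beta=\iota_{(\cof B)Y}dv_{c\hat\gamma}$.

On each $\Delta_j$ take the rotationally symmetric primitive of $F$ that is a multiple of $d\alpha$. Its norm is at most $C/\vartheta$, by the remark before \eqref{flux}. Cut it off between $\vartheta_0/2$ and $\vartheta_0$, and call the sum of these forms $\beta_0$. Then $F-d\beta_0$ vanishes where $\vartheta<\vartheta_0/2$. By \eqref{flux} it equals $F_0+o(1)$, where $F_0$ is a fixed smooth form supported in the annuli $\vartheta_0/2\le\vartheta\le\vartheta_0$.

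Let $\Sigma'$ be the link minus the discs $\{\vartheta\le\vartheta_0/4\}$. Both $\Sigma'$ and $O_i\cap\Sigma'$ are connected. Fix a 2-form $\nu\ge0$ of integral $1$ and a 1-form $\beta_1$, both compactly supported in $O_i\cap\Sigma'$, with $d\beta_1=F_0-(\int F_0)\nu$. The form $F-d\beta_0-d\beta_1-\Phi\nu$ is $o(1)$, has integral zero, and is supported in a fixed compact subset of $\Sigma'$. So it has a primitive $\beta_2=o(1)$ with compact support in $\Sigma'$.

Put $\beta=\beta_0+\beta_1+\beta_2$. Then $F-d\beta=\Phi\nu\ge0$. By \eqref{h}, $|dh_\lambda|$ is at most $\eta\vartheta$ on the discs, is $o(1)$ on $O_i$, and is bounded elsewhere. Hence $|\beta||dh_\lambda|=o(1)$. Finally, $\Phi\nu$ is cohomologous to a positive form, so an arbitrarily small change of $\beta$ makes $F-d\beta$ positive.

\emph{Step 2. The path.} Fix $\eta$ and $c_0<1$ within the threshold. By \eqref{flux},
\[
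\Phi(c\hat\gamma,h_\lambda)=(1-\lambda)S_i(P)+\lambda r_i\sum_j\kappa_{ij}+(1-c)\int h_\lambda\,dv_{\hat\gamma}+O(\varepsilon).
\]
First keep $\lambda=0$ and decrease $c$ from $1$ to $c_0$. Then $\Phi>0$ for small $\varepsilon$. Next keep $c=c_0$ and increase $\lambda$ to $1$. Since $r_i\sum_j\kappa_{ij}-S_i(P)\to0$ as $P\to P_0$, we still have $\Phi>0$.

We have reached a constant function and a metric of area less than $4\pi$. Join this metric to a round one through metrics of area less than $4\pi$. All these pairs are good. A reparametrization makes the path smooth.
\end{proof}

\subsection{The vertices}\label{vertices}
We first turn the path into a family with two pointwise inequalities. A dot denotes $\partial_t$.

\begin{lemma}\label{family}
There is a smooth family $(\gamma_t,h_t)$, $t\in[-t_*,0]$, with $(\gamma_0,h_0)=(\hat\gamma,h)$ and
\[
B_t>0,\qquad \dot h_t>0,\qquad \mathfrak m_t:=\dot h_t(K_{\gamma_t}-1)-\tfrac12\langle\cof B_t,\dot\gamma_t\rangle>0 .
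\]
Near $t=-t_*$, the metric $\gamma_t$ is a fixed round metric of curvature greater than $1$, and $h_t=e^tr_i$.
\end{lemma}
\begin{proof}
Let $(\gamma^\lambda,h^\lambda)$, $\lambda\in[0,1]$, be the path of Lemma \ref{path}, taken constant near $\lambda=1$. The conditions \eqref{good} are open, and convex in $Y$. So we can choose $Y^\lambda$ smooth in $\lambda$ and zero near $\lambda=1$. Put $\lambda=-t/t_*$, let $\psi_t$ be the flow of $Y^{\lambda(t)}$ with $\psi_0=\mathrm{id}$, and set
\[
\gamma_t=\psi_t^*\gamma^{\lambda},\qquad h_t=e^t\psi_t^*h^{\lambda}.
\]
The Ricci identity gives $\dv(\cof B)=(1-K_\gamma)\,dh$. It follows that
\begin{align*}
\dot h_t&=e^t\psi_t^*\big(h+Y(h)+O(1/t_*)\big),\\
\mathfrak m_t&=e^t\psi_t^*\big(h(K_\gamma-1)-\dv((\cof B)Y)+O(1/t_*)\big).
\end{align*}
Both are positive for large $t_*$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{local}]
Fix $\eta$ as in Lemma \ref{path}, and a neighborhood of $P_0$ in which Proposition \ref{W} and Lemma \ref{path} apply at every vertex. Let $(l,q,0)$ lie in it and have all $S_i>0$. Choose $k>0$ so small that the same holds for $P=(l,q,k)$. Smooth the edges as in Lemma \ref{edges}, and fix the families of Lemma \ref{family}. Let $\chi_t$ be $\chi$ times a nonnegative cutoff in $t$, which is $1$ near $0$ and $0$ near $-t_*$. Then
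\begin{equation}\label{dh}
|dh_t|^2+|d\chi_t|^2\le C(\chi_t+t^2).
\end{equation}

\emph{Step 1. A slowly varying cone.} Let $s_1<s_0/2$ and $\delta>0$ be small. Put $t(s)=\delta\,\tau(s)$, where $\tau\le0$ is smooth, vanishes for $s\ge2s_1$, and equals $\log(s/2s_1)$ for $s\le s_1$. On the part of the ball where $t(s)\ge-t_*$, replace the metric and the function by
\[
g=ds^2+\sn^2(s)\,\gamma_{t(s)},\qquad W=\text{const}+\tfrac12s^2-s\,h_{t(s)}-s^3\chi_{t(s)} .
\]
The constants in the following estimates do not depend on $s_1$ or $\delta$.

For $s\le s_1$ the level sets of $s$ have shape operator $\ct(s)I+\frac{\delta}{2s}\dot\gamma$. The Gauss, Codazzi and Riccati equations give
\begin{align*}
-G(\partial_s,\partial_s)&=k+(K_{\gamma_t}-1)/\sn^2s+O(\delta/s^2),\\
G(\partial_s,e)&=O(\delta/s^2),\\
-G^\perp&=kI-\frac{\delta}{2s^2}\big(\cof\dot\gamma+O(\delta+s^2)\big).
\end{align*}
Differentiating $W$ gives
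\begin{align*}
A(\partial_s,\partial_s)&=6s\chi_t+\frac{\delta}{s}\big(\dot h_t+O(\delta+s^2)\big),\\
|A(\partial_s,e)|&\le C\delta/s+Cs(|dh_t|+|d\chi_t|),\\
A^\perp&=s^{-1}\big(B_t+O(\delta+s^2)\big).
\end{align*}
Note that $s^2|t|\le C\delta s_1^2$. By \eqref{dh}, the Schur complement of $A^\perp$ is at least
\[
6s\chi_t+c\delta/s-C\delta^2/s-Cs^3(\chi_t+t^2).
\]
This is positive when $s_1$ and $\delta$ are small, so $A>0$ for $s\le s_1$. Pairing $-G$ with $A$, we get
\[
\tfrac12\mu=\frac1s\Big(k\tr B_t+6\chi_t(K_{\gamma_t}-1)+O(s^2)\Big)+\frac{\delta}{s^3}\Big(\mathfrak m_t+O(\delta+s^2)\Big).
\]
By \eqref{reservoir}, the first bracket is at least $c-C|t|$ for small $s_1$. The loss $C|t|/s\le Cs_1^2\delta/s^3$ is absorbed by the second term. We fix $s_1$ so small that, for all small $\delta$,
\begin{equation}\label{mulower}
\mu\ge c\Big(\frac1s+\frac{\delta}{s^3}\Big)\ge\frac{2c\sqrt\delta}{s^2}\qquad(s\le s_1).
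\end{equation}

\emph{Step 2. Strict positivity.} On $s_1\le s\le2s_1$ we have changed $g$ and $W$ by $O(\delta)$ in $C^2$. Outside the balls $\{s<s_1\}$ we therefore have $A\ge-C\delta g$ and $\mu\ge c$, where the constants may now depend on $s_1$. Multiply $W$ by $1-\delta^{2/3}$. This replaces $A$ and $\mu$ by
\[
(1-\delta^{2/3})A+\delta^{2/3}g\qquad\text{and}\qquad(1-\delta^{2/3})\mu+\delta^{2/3}R .
\]
The scalar curvature is $O(s^{-2})$ in those balls and is bounded outside them. By \eqref{mulower}, both new quantities are positive everywhere when $\delta$ is small.

\emph{Step 3. Caps.} Near the inner boundary $t=-t_*$, the metric is $ds^2+\phi(s)^2g_{S^2}$ with $\phi=K_{\gamma_*}^{-1/2}\sn s$. So $0<\phi'<1$ and $\phi''<0$. There $W$ is radial and $W''<1$. Also $W'<0$, because $s=2s_1e^{t/\delta}$ is much smaller than $e^{t}r_i$.

Continue $\phi$ to the left with the same two inequalities, until it closes up at some $s=s_*$ as a small round spherical cap. Continue $W$ with $W'<0$ and $W''<1$, so that it equals $\text{const}-(s-s_*)^2$ near $s_*$. On the added ball $A>0$, and the sectional curvature is positive. Hence $\mu>0$ there.

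We have obtained a closed smooth manifold with $A>0$ and $\mu>0$. It is homeomorphic to $M$, and so diffeomorphic to $M$, since the dimension is three. Theorem \ref{smooth} completes the proof.
\end{proof}

\section{Rigidity and applications}\label{sec6}
\subsection{Nonnegative curvature}
We use two known facts. The matrix $\partial K/\partial r$ is symmetric, and its kernel is spanned by $r$ (\cite{CR,G2}; see \cite[Lemma 2.2]{GJS}). So its image is $r^\perp$. Next, $\sum_iS_i=\sum_{\{ij\}}\kappa_{ij}l_{ij}$, and the Schl\"afli formula gives
\begin{equation}\label{schlafli}
d\Big(\sum_iS_i\Big)=\sum_{\{ij\}}\kappa_{ij}\,dl_{ij}.
\end{equation}

\begin{proof}[Proof of Theorem \ref{main} and Corollary \ref{geroch}]
Suppose first that $K\not\equiv0$. Then $\lambda=\sum K_ir_i/\sum r_i>0$, and $(\lambda-K_i)_i\in r^\perp$. So there is a curve of packings $r(t)$ through $r$ with
\[
K_i(r(t))=(1-t)K_i+t\lambda+O(t^2).
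\]
This is positive for small $t>0$, and Theorem \ref{local} applies.

Now suppose that $K\equiv0$ and that some $\kappa_{ij}\ne0$. Consider the differential of $(l,q)\mapsto(S_i)_i$ at the packing. Variations among ball packings give $\delta S_i=r_i\,\delta K_i$, and these fill the hyperplane $\sum_i\delta S_i=0$. By \eqref{schlafli}, the variation $\delta l=\kappa$ has image outside this hyperplane. So the differential is onto. Hence there are pairs $(l,q)$ arbitrarily close to the packing with all $S_i>0$, and Theorem \ref{local} applies again.

A flat packing has $K\equiv0$, so the corollary follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{cover}]
By \cite{SY,GL,P}, a closed orientable 3-manifold admits positive scalar curvature if and only if it is a connected sum of spherical space forms and copies of $S^1\times S^2$. Equivalently, its fundamental group is virtually free. This property is unchanged by passing to a finite cover, so Theorem \ref{main} gives the ``if'' part.

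Conversely, such a manifold is finitely covered by $S^3$ or by a connected sum of copies of $S^1\times S^2$. For $S^3$ use the boundary of the 4-simplex. The boundary of the union of the 4-simplices $\{j,\dots,j+4\}$, $j\in\mathbb Z/20$, is a triangulation of $S^1\times S^2$ with $12$ tetrahedra at each vertex \cite{Ku}. Form a chain of connected sums along disjoint tetrahedra. Then each vertex lies in at most $22$ tetrahedra. With equal radii,
\[
K_i\ge4\pi-22\big(3\arccos\tfrac13-\pi\big)>0 .\qedhere
\]
\end{proof}

\subsection{The positive mass theorem}
\begin{proof}[Proof of Theorem \ref{pmt}]
Suppose first that $r$ is a constant multiple of $r^0$ outside a finite set. Passing to a quotient of a large period cell gives a packing with $K\ge0$ on $T^3\#X$, where $X$ is a closed manifold. This has no metric of positive scalar curvature \cite{SY,GL}, so $r$ is flat by Theorem \ref{main}.

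Now suppose that $m<0$. Let $\alpha_1$ be the solid angle at vertex $1$ of a tetrahedron, and put $y_j=1/r_j$. By \cite[formula (7)]{G1}, $\partial\alpha_1/\partial r_2$ is a positive multiple of
\[
y_1(y_2+y_3+y_4)+y_2(y_1+y_3+y_4)-(y_3-y_4)^2 .
\]
For $r^0$ all $y_j$ lie in $\{1,1+\sqrt2\}$, so this is at least $4$. Put $u_i=r_i/r_i^0$. Then $\partial K_i/\partial u_j<0$ for $j\sim i$, as long as $u$ is close to $1$ on the star of $i$.

Choose $R_0$ so that $u_i$ is less than $1$ and close to $1$ whenever $|x_i|\ge R_0$. Choose $c<1$ greater than all $u_i$ with $R_0\le|x_i|\le R_0+10$. Put $u_i'=\min(u_i,c)$ for $|x_i|\ge R_0$, and $u_i'=u_i$ elsewhere. This defines a ball packing, and $u'=c$ outside a finite set.

Where $u_i'=u_i$, monotonicity gives $K_i(u')\ge K_i(u)\ge0$. Where $|x_i|\ge R_0$ and $u_i'=c$, comparison with the flat packing $cr^0$ gives $K_i(u')\ge0$. The last inequality is strict if a neighbor has $u'<c$, and this happens at some vertex. So the new packing has nonnegative curvature and is not flat. This contradicts the first paragraph.
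\end{proof}

\subsection{General piecewise flat metrics}
Theorem \ref{local} does not extend to all pairs $(l,q)$, even under the Delaunay condition.

\begin{example}\label{spike}\rm
Take any triangulation of any closed 3-manifold, with unit edge lengths. Replace each tetrahedron by the cone over its boundary, and give all new edges a large length $\ell$. Take $q=0$, so that $S_i=\frac12\sum_jl_{ij}\kappa_{ij}$. Each new tetrahedron contains its circumcenter, so the metric is Delaunay. A new edge lies in three tetrahedra, whose dihedral angles there tend to $\pi/3$ as $\ell\to\infty$. It therefore contributes about $\pi\ell/2$ to each endpoint. The old edges contribute a bounded amount. Hence $S_i>0$ at every vertex for large $\ell$.
\end{example}

\section{Appendix}
\subsection{Regularized maxima and minima}
Let $\psi$ be a smooth convex function with $\psi(x)=\max(x,0)$ for $|x|\ge1$. The regularized maximum of width $\delta$ is
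\[
{\max}_\delta(a,b)=b+\delta\,\psi\big((a-b)/\delta\big),
\]
and $\min_\delta(a,b)=-\max_\delta(-a,-b)$. It equals $\max(a,b)$ where $|a-b|\ge\delta$, and it lies between $\max(a,b)$ and $\max(a,b)+\delta$. If $a$ and $b$ are smooth functions, then
\[
{\max}_\delta(a,b)\ge\psi'a+(1-\psi')b,\qquad \nabla^2{\max}_\delta(a,b)\ge\psi'\nabla^2a+(1-\psi')\nabla^2b ,
\]
with $0\le\psi'\le1$. So $\max_\delta$ preserves the condition $B>0$, and $\min_\delta$ preserves the condition $A>0$.

\subsection{The proof of Lemma \ref{h1}}
\begin{proof}
It suffices to work in one spherical triangle $\Delta$ of the link. There $h^0$ is the support function of a compact subset of $\R^3$, and $h^0=r_i$ on $\Omega_i$. It is positive on $\Delta$, because every point of $\Delta$ has positive inner product with some vertex of $\Delta$.

Let $\zeta\ge0$ be smooth, zero near $\partial\Delta$, and equal to $1$ near the closure of $\Delta\setminus\Omega_i$. For small $c>0$, the function $h_a=r_i-c\zeta$ has $B>0$.

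Averaging $h^0$ over small rotations gives a smooth support function, which has $B\ge0$. Multiply it by a constant slightly less than $1$, and add a much smaller positive constant. We obtain a smooth $h_b>0$ with $B>0$ and $h^0-c/2<h_b<h^0$ on $\Delta$.

Let $h^1=\max_\delta(h_a,h_b)$ on $\Omega_i\cap\Delta$, and $h^1=h_b$ on the rest of $\Delta$. For small $\delta$ the two definitions agree where $\zeta=1$. Moreover $h^1\le h^0$, and $h^1=r_i$ near $\partial\Delta$.
\end{proof}

\end{document}
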